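\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\def\bR{\mathbb{R}}
\def\bN{\mathbb{N}}
\def\bZ{\mathbb{Z}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cE{\mathcal{E}}
\def\cT{\mathcal{T}}
\def\cP{\mathcal{P}}
\def\sD{\mathsf{D}}
\def\sM{\mathsf{M}}
\def\sW{\mathsf{W}}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\one{\mathbf{1}}
\def\tn#1{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{The Excitation Spectrum of Dilute Bose Gases\\ on All Polynomial Length Scales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $N$ bosons on the unit torus, the interactions $N^{2-2\kappa}V(N^{1-\kappa}x)$ connect the Gross--Pitaevskii regime ($\kappa=0$) with the thermodynamic limit ($\kappa=2/3$). We prove Bogoliubov's prediction for the excitation spectrum for every $\kappa<2/3$, with a relative error that vanishes as $N\to\infty$. The repulsive potential $V$ need not be small. In particular, we determine the spectral gap and we verify Landau's criterion, with the sharp critical velocity, for momenta up to and beyond the inverse healing length.
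\end{abstract}

\section{Introduction and main result}

Let $N$ bosons move on the torus $\bR^3/\bZ^3$, with Hamilton operator
\begin{equation}\label{eq:H}
H_N^\kappa=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}^N N^{2-2\kappa}V(N^{1-\kappa}(x_i-x_j))
\end{equation}
acting on permutation symmetric functions. The potential $V\geq0$ is bounded, radial and compactly supported. Its scattering length $\mathfrak a$ is defined by the solution of $(-2\Delta+V)f=0$ that equals $1-\mathfrak a/|x|$ for large $|x|$. For $\kappa=0$, (\ref{eq:H}) describes the Gross--Pitaevskii regime. For $\kappa=2/3$ it describes, after rescaling, a gas of fixed density in the thermodynamic limit.

Denote by $E_N^\kappa$ the ground state energy and by $\cP=-i\sum_j\nabla_{x_j}$ the total momentum. According to Bogoliubov \cite{Bog}, the low-lying joint spectrum of $H_N^\kappa-E_N^\kappa$ and $\cP$ is that of free quasi-particles with momenta $p\in\Lambda_+^*=2\pi\bZ^3\setminus\{0\}$ and energies
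\[
\epsilon_N(p)=\sqrt{|p|^4+c_N^2p^2},\qquad c_N=\sqrt{16\pi\mathfrak aN^\kappa}.
\]
The resulting linear lower bound on the energy in terms of the momentum is Landau's criterion for superfluidity \cite{Lan}. Precise conjectures are formulated in \cite{CDZ}.

Seiringer \cite{Sei} proved Bogoliubov's prediction in the mean-field limit, and Derezi\'nski and Napi\'orkowski \cite{DN} treated mean-field systems in growing volumes. Boccato, Brennecke, Cenatiempo and Schlein reached singular interactions in \cite{BBCS1} and the case $\kappa=0$ in \cite{BBCS2}. Very small $\kappa>0$ were covered by Brennecke, Caporaletti and Schlein \cite{BCS}, and $\kappa<1/8$ by Brooks \cite{Br}. To our knowledge, this is the largest range in the literature. Other quantities are understood on longer scales. The Lee--Huang--Yang lower bound for the energy \cite{FS} and its analogue for the free energy \cite{HHNST} hold in the thermodynamic limit. Condensation beyond the Gross--Pitaevskii regime is proved in \cite{F,J}, and condensation in the thermodynamic limit has been announced in \cite{OAI}. These results do not resolve individual eigenvalues.

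Our main theorem covers the whole interval $0<\kappa<2/3$.

\begin{theorem}\label{thm:main}
Let $V\in L^\infty(\bR^3)$ be non-negative, radial and compactly supported, with $\mathfrak a>0$. Fix $0<\kappa<2/3$. There exists $\eps>0$ such that the following holds as $N\to\infty$.
\begin{itemize}
\item[a)] Let $(\lambda,k)$ be a joint eigenvalue of $(H_N^\kappa-E_N^\kappa,\cP)$ with $\lambda\leq N^{\kappa+\eps}$. Then there are integers $n_p\geq0$, almost all zero, such that
\begin{equation}\label{eq:main}
k=\sum_{p\in\Lambda_+^*}n_p\,p,\qquad \lambda=\big(1+O(N^{-\eps})\big)\sum_{p\in\Lambda_+^*}n_p\,\epsilon_N(p).
\end{equation}
The error is uniform in $(\lambda,k)$.
\item[b)] For every fixed $j$, the $j$-th eigenvalue of $H_N^\kappa-E_N^\kappa$ equals $1+O(N^{-\eps})$ times the $j$-th eigenvalue of $\sum_{p\in\Lambda_+^*}\epsilon_N(p)a_p^*a_p$. Eigenvalues are counted with multiplicity.
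\end{itemize}
\end{theorem}

Since $\epsilon_N(p)\geq c_N|p|$, the triangle inequality gives Landau's criterion.

\begin{cor}\label{cor}
Under the same assumptions, the spectral gap of $H_N^\kappa$ is $2\pi c_N(1+O(N^{-\eps}))$, and
\begin{equation}\label{eq:landau}
H_N^\kappa-E_N^\kappa\geq\min\big\{(1-CN^{-\eps})\,c_N|\cP|,\ N^{\kappa+\eps}\big\}.
\end{equation}
\end{cor}

{\it Remarks:}
\begin{itemize}
\item[1)] After rescaling, (\ref{eq:H}) describes a gas with the fixed potential $V$ and density $\rho\to0$, in a box with side of order $\mathfrak a(\rho\mathfrak a^3)^{-M}$, where $M=(1-\kappa)/(2-3\kappa)$. The healing length corresponds to $M=1/2$, and \cite{Br} covers $M<7/13$. Theorem \ref{thm:main} allows every finite $M>1/2$. It does not cover the thermodynamic limit $\kappa=2/3$ itself.
\item[2)] The energy window in a) contains the linear and the quadratic part of the dispersion, and states with more than $N^{\kappa/2}$ excitations. Part a) is an inclusion. We prove the converse, with multiplicities, only for the eigenvalues in b).
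\item[3)] In their ranges, \cite{BBCS2,BCS,Br} obtain absolute errors $o(1)$ and also compute $E_N^\kappa$. For large $\kappa$ only the relative error is expected to vanish. Indeed, the predicted correction to the speed of sound moves the lowest levels by an amount of order $N^{2\kappa-1}$.
\item[4)] The constant $c_N$ in (\ref{eq:landau}) is asymptotically attained by the first excited state. Some cutoff is necessary, since a boost of the ground state has momentum $2\pi N$ and excitation energy $4\pi^2N$.
\end{itemize}

The proofs in \cite{BBCS1,BBCS2,BCS,Br} compare the Hamiltonian with a quadratic operator, up to errors smaller than the gap. These errors grow with the volume. As $\kappa\to2/3$, every fixed order of the low-density expansion of $E_N^\kappa$ eventually exceeds the gap.

We use instead a ground state representation, as in Feynman's theory of phonons \cite{Fey}. We construct a function $S$ and a number $e$ such that, on low-energy states and up to an arbitrary power of $1/N$,
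\[
H_N^\kappa-e\simeq\sum_j(\nabla_j-\nabla_jS)^*(\nabla_j-\nabla_jS).
\]
The function $e^S$ is a rigorous version of the Jastrow--Feenberg expansion \cite{Fee}, including the long-range pair correlations of \cite{RC}. The constant $e$ contains all extensive terms, and we never compute it. We then remove a particle from an eigenvector with excitation energy $\lambda$, and divide by the correlations between this particle and the others. Some Fourier mode $p$ of the result is an approximate eigenvector for $N-1$ particles, with excitation energy $\lambda-\epsilon_N(p)$ and with an error that is small \emph{compared with $\epsilon_N(p)$}. Iteration gives a). Multiplicities follow by deforming the scattering length until the result of \cite{BBCS2} applies.

Section \ref{sec:not} fixes the notation. In Section \ref{sec:dens} we show that low-energy states have almost constant density everywhere in the box. The properties of $S$ are stated in Section \ref{sec:S}, in Theorem \ref{thm:S}, whose proof is postponed to Section \ref{sec:con}. Section \ref{sec:flat} proves condensation in the form we need, and Section \ref{sec:rem} contains the removal argument. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

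\section{Notation and scaling}\label{sec:not}

Let $V_0(x)=\mathfrak a^2V(\mathfrak ax)$, so that $v(x)=a^{-2}V_0(x/a)$ has scattering length $a$. On the torus $\Lambda$ of side $L$ we consider
\[
H_n=\sum_{j=1}^n-\Delta_j+\sum_{i<j}^nv(x_i-x_j),\qquad E_n=\inf\operatorname{spec}H_n,\qquad \rho=\frac N{L^3},\qquad g=\frac{8\pi aN}L .
\]
Up to unitary equivalence, $L^2H_n$ depends only on $n,N,g$, so we are free to choose $L$. For $g=8\pi\mathfrak aN^\kappa$ we have $L^2H_N\simeq H_N^\kappa$. We fix $\kappa<\kappa_1<2/3$ and assume throughout that
\begin{equation}\label{eq:range}
N^{-10}\leq g\leq N^{\kappa_1},\qquad n=N+O(N^{1/2}).
\end{equation}
All estimates are uniform in this range, for $N$ large. We write $A\lesssim A'$ if $A\leq C(\log N)^CA'$.

For a configuration $X=(x_j)$ we set $X(\ph)=\sum_j\ph(x_j)$, and $X+x$ is obtained by adding the point $x$. The annihilation operators are $(a_x\Phi)(X)=\sqrt n\,\Phi(x,X)$. The letter $B$ denotes an arbitrary ball of radius one. Functions on $\bR^3$ are periodized when they are used on $\Lambda$. We fix a smooth radial probability density $\tilde h$ supported in $|x|\leq1/4$, and set $h=\tilde h*\tilde h$ and $h_r=r^{-3}h(\cdot/r)$. Note that $|\nabla h|^2\leq Ch$. Ground states on $L^2(\Lambda^n)$ are positive, unique and symmetric, so $H_n\geq E_n$ also holds without symmetry.

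Let $f$ now be the scattering solution of $v$. For $a\ll r\leq1$, the function $u_r=1-f-a\,h_r*|x|^{-1}$ is supported in $|x|\leq r$, and
\begin{equation}\label{eq:ur}
v(1-u_r)+2\Delta u_r=8\pi ah_r+O(a/r)\,v,\qquad |u_r|\leq\frac{Ca}{|x|+a},\qquad|\nabla u_r|\leq\frac{Ca}{(|x|+a)^2}.
\end{equation}

\section{Bounds on the density of low-energy states}\label{sec:dens}

In this section we choose $L=\max(1,g^{1/2})$. Then $\rho\geq N^{1-3\kappa_1/2}$. Moreover, either $8\pi a\rho=1$, or $8\pi a\rho<1$ and $L=1$.

\begin{prop}\label{prop:dens}
There is $\alpha>0$ such that $\Pi=\one(H_n-E_n\leq\rho^\alpha)$ satisfies
\begin{equation}\label{eq:corr}
\|a_{x_1}\cdots a_{x_k}\Pi\|\leq C_k\rho^{k/2}
\end{equation}
for all $k$ and $x_1,\dots,x_k$. Furthermore $\|\one_{\mathcal D^c}\Pi\|\leq e^{-\rho^\alpha}$, where $\mathcal D$ is the set of $X$ such that $|X(\ph)-\rho\int\ph|\leq\rho^{1-\alpha}\|\ph\|_{C^1}$ for all $\ph$ supported in a unit ball.
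\end{prop}

To prove it, we add to $H_n$ an external potential $X(U)$ with $\|U\|_\infty\leq2\rho^{-1/2}$. Let $\Theta\geq0$ be the new ground state, $\psi_x=a_x\Theta$ and $\varrho(x)=\|\psi_x\|^2$. In each particle number sector, let $\cH\geq0$ be the new Hamiltonian minus its ground state energy. Let $\mu_n$ be the difference of the ground state energies for $n$ and $n-1$ particles.

\begin{lemma}\label{lm:crude}
We have $\mu_n\leq8\pi a\rho+C\rho^{-1/3}$ and $\|a_{x_1}\cdots a_{x_k}\Theta\|\leq C_k\rho^{k/2}$. For $R\geq1$ and $x\in\Lambda$,
\begin{equation}\label{eq:ins}
\mu_{n+1}\leq8\pi a\,(h_R*\varrho)(x)+CR^{-2}+C\rho^{-1/3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $d=\rho^{-1/3}$ and $f_d=\min(1,f/f(d))$. For a probability density $w$ we use the trial state $w(x)^{1/2}\min_jf_d(x-x_j)\,\Theta(X)$, in the spirit of \cite{Dy}. We have $\int(2|\nabla f_d|^2+vf_d^2)=8\pi a/(1-a/d)$ and $\int(1-f_d^2)\leq Cad^2$. Hence
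\[
\mu_{n+1}\leq\int|\nabla\sqrt w|^2+8\pi a\int w\varrho+C\rho^{-1/3}
\]
for constant $w$, and also for $w=h_R(x-\cdot)$ once we know that $\varrho\leq C\rho$. It only remains to bound the correlation functions.

For a real Lipschitz function $m$ we have $\langle m\Theta,\cH m\Theta\rangle=\|\Theta\nabla m\|^2$. Separating the first particle and using $\mu_n\leq2$, we get
\begin{equation}\label{eq:remove}
\|\nabla_1(m\Theta)\|^2+\sum_{j\geq2}\langle m\Theta,v(x_1-x_j)m\Theta\rangle+\langle m\Theta,\cH_{n-1}m\Theta\rangle\leq3\|m\Theta\|^2+\|\Theta\nabla m\|^2 .
\end{equation}
Let $w=e^{-|\cdot-x_0|}$ and $Y=X(w)$. We claim that $\langle Y^k\rangle\leq C_k\rho^k$ in the state $\Theta$. This is trivial if $L=1$, so let $8\pi a\rho=1$. By \cite{LY}, the Neumann energy of $p$ particles in a cube of side $l$ is at least $4\pi ap^2l^{-3}(1-Cy^{1/17})$, if $y=pa^3/l^3$ is small and $l/a>Cy^{-6/17}$. We use this for $1\leq l\leq2$ and $p=\lceil A\rho\rceil$, with a large constant $A$. By superadditivity, any number $p'$ of particles in such a cube have energy at least $cA(p'-p)$. Take $m=w(x_1)^{1/2}Y^{k/2}$ in (\ref{eq:remove}), symmetrize, and divide $\Lambda$ into cubes. This gives
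\[
cA\,\langle(Y-CA\rho)Y^k\rangle\leq C\langle Y^{k+1}\rangle+Ck^2\langle Y^k\rangle ,
\]
and the claim follows by induction. Finally, $v\geq0$ and the Trotter formula yield the pointwise bound
\begin{equation}\label{eq:trotter}
a_{x_1}\cdots a_{x_k}\Theta\leq e^{3kt}e^{-t\cH}\int\prod_ie^{t\Delta}(x_i,y_i)\,a_{y_1}\cdots a_{y_k}\Theta\,dy .
\end{equation}
With $t=1$ and Jensen's inequality, the lemma follows.
\end{proof}

From (\ref{eq:remove}) we also obtain $\int_B\|\nabla\psi_x\|^2dx\leq C\rho$. Next we show that $\psi_x$ approximately solves the Gross--Pitaevskii equation. We use a dressing of $a_x$ similar to the one in \cite{Br}. For $\rho^{-1/10}\leq r\leq1$ and real $\ph$ supported in a unit ball, let
\[
W_x=X(u_r(x-\cdot)),\quad \nu_x=8\pi aX(h_r(x-\cdot)),\quad\psi(\ph)=\int\ph(x)\psi_x\,dx,\quad\Gamma(\ph)=\int\ph(x)W_x\psi_x\,dx .
\]
Lemma \ref{lm:crude} gives $\|W_x\psi_x\|\leq Cr^2\rho^{1/2}$ and $\|\nu_x\psi_x\|\leq C\rho^{1/2}$. We call a real $(n-1)$-particle vector $\Xi$ a \emph{test vector} if, for all $y,z,B$,
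\[
\|\Xi\|^2+\|\cH^{1/2}\Xi\|^2\leq\rho,\quad\|a_y\Xi\|^2\leq\rho^2,\quad\|a_ya_z\Xi\|^2\leq\rho^3,\quad\int_B\|\nabla a_y\Xi\|^2dy\leq\rho^2 .
\]
The positive part of a test vector is a test vector. Both $\psi(\ph)$ and $\Gamma(\ph)$ are $C\|\ph\|_\infty$ times test vectors. This follows from Lemma \ref{lm:crude}, from $\rho\|\nabla u_r\|_2^2\leq C$, and from (\ref{eq:remove}), where $m$ is a cutoff in one or two variables, multiplied by $W$ in the case of $\Gamma(\ph)$.

\begin{lemma}\label{lm:GP}
For every test vector $\Xi$,
\[
\Big|\Big\langle\Xi,\ \cH\big(\psi(\ph)-\Gamma(\ph)\big)-\psi(\Delta\ph)+\int\ph(x)(\nu_x-\mu_n)\psi_x\,dx\Big\rangle\Big|\leq Cr\rho\|\ph\|_{C^2}.
\]
\end{lemma}

\begin{proof}
The Schr\"odinger equation for $\Theta$ gives
\[
\begin{split}
(\cH-\mu_n-\Delta_x+U(x))\big[(1-W_x)\psi_x\big]=&-\sum_j\big(v(1-u_r)+2\Delta u_r\big)(x-x_j)\,\psi_x\\
&+\sum_{i\neq j}v(x-x_i)u_r(x-x_j)\psi_x+2\operatorname{div}(\psi\nabla W),
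\end{split}
\]
where the last term involves derivatives in $x$ and in $X$. Pair this with $\ph(x)\Xi$. The last term contributes $O(\|\nabla u_r\|_1\rho^2)=O(r\rho)$. The double sum contributes $O(\|v\|_1\|u_r\|_1\rho^3)=O(r^2\rho)$. In the first sum we insert (\ref{eq:ur}). On the left we drop $U$, and we drop $W_x$ except in the term with $\cH$.
\end{proof}

The next lemma is an Agmon estimate. It turns bounds on $\varrho$ into bounds on configurations.

\begin{lemma}\label{lm:agmon}
Fix a sign. Let $\|U\|_\infty\leq\rho^{-1/2}$, $\rho^{-1/100}\leq\delta\leq1$ and $\rho^{-1}\leq r\ll1$. Suppose that $\pm r^5(h_r*\varrho-\rho)\leq\delta\rho$ for all external potentials within distance $\rho^{-1/2}$ of $U$. Let $\mathcal A$ be the set of $X$ with $\sup_x\pm r^5\big(X(h_r(x-\cdot))-\rho\big)>4\delta\rho$. Then $\|\one_{\mathcal A}\one(\cH\leq\rho^{1/4})\|\leq e^{-\rho^{1/4}}$.
\end{lemma}

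\begin{proof}
Fix $x$, and let $w=r^5h_r(x-\cdot)$, $Z=\pm(X(w)-\rho r^5)$ and $\Pi'=\one(\cH\leq\rho^{1/4})$. The assumption for $U\mp\rho^{-1/2}w$ implies $\cH\geq\rho^{-1/2}(Z-\delta\rho)$. With $Y=\rho^{-1/2}(2\delta\rho-Z)_+$ we therefore have $\cH+Y\geq\delta\rho^{1/2}$, and
\[
\Pi'=\int_0^\infty e^{-t(\cH+Y)}\,Y\,e^{t\cH}\Pi'\,dt .
\]
Let $d$ be the distance to $\{Z\leq2\delta\rho\}$. Since $\|e^de^{-t(\cH+Y)}e^{-d}\|\leq e^{-t(\delta\rho^{1/2}-1)}$, we find $\|e^d\Pi'\|\leq CN$. The function $X(w)^{1/2}$ has bounded gradient, so $d\geq c\delta\rho^{1/2}$ on $\{Z\geq3\delta\rho\}$. A union bound over a net of $N^C$ points $x$ concludes the proof.
\end{proof}

\begin{lemma}\label{lm:one}
There is $0<\alpha_0<1/100$ such that $t^5|h_t*\varrho-\rho|\leq\rho^{1-\alpha_0}$ whenever $t\leq1$ and $\|U\|_\infty\leq\rho^{-1/2}$.
\end{lemma}

\begin{proof}
Let $b_x=\psi(h_\ell(x-\cdot))\geq0$ and $\Gamma_x=\Gamma(h_\ell(x-\cdot))$. Then $\int_B\|b_x-\psi_x\|^2\leq C\ell^2\rho$. Lemma \ref{lm:GP} with $\Xi=\Gamma_x$ gives
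\begin{equation}\label{eq:bG}
\|\cH^{1/2}(b_x-\Gamma_x)\|^2=\langle b_x,\cH(b_x-\Gamma_x)\rangle+O(r\ell^{-8}\rho).
\end{equation}

\emph{Step 1: upper bound.} Here we allow $\|U\|_\infty\leq2\rho^{-1/2}$, and choose $r=\rho^{-1/10}$, $\ell=\rho^{-1/100}$. By (\ref{eq:bG}) and Lemma \ref{lm:GP} with $\Xi=b_x$,
\[
\tfrac12\Delta\|b\|^2-\|\nabla b\|^2=\langle b,\Delta b\rangle\geq\langle b,h_\ell*(\nu\psi)\rangle-\mu_n\|b\|^2-C\ell\rho .
\]
We convolve with $h_t$. Up to $O(t^{-4}\ell\rho)$, the first term on the right then equals $h_t*\langle\psi,\nu\psi\rangle$. Since $h=\tilde h*\tilde h$, it equals, with the same accuracy, the average of $8\pi a\langle X(\tilde h_r(z-\cdot))^2\rangle$ over $z$ with weight $h_t$. By Jensen's inequality, $y=\rho^{-1}h_t*\|b\|^2$ satisfies
\begin{equation}\label{eq:sub}
\tfrac12\Delta y\geq\rho^{-1}h_t*\|\nabla b\|^2+8\pi a\rho\,y^2-\mu_ny-Ct^{-4}\ell .
\end{equation}
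Take $t=1$ and average over $\Lambda$. The mean of $y$ is $1+O(\ell)$, so Lemma \ref{lm:crude} yields
\begin{equation}\label{eq:mun}
\mu_n=8\pi a\rho+O(\rho^{-1/100}),\qquad L^{-3}\int\|\nabla b\|^2\leq C\ell\rho .
\end{equation}
If $L=1$, the Poincar\'e inequality gives $\|\varrho-\rho\|_1\leq C\ell^{1/2}\rho$, and we are done. From now on $8\pi a\rho=1$. Evaluating (\ref{eq:sub}) at a maximum of $y$, we obtain
\begin{equation}\label{eq:upper}
t^5(h_t*\varrho-\rho)\leq C\rho^{1-1/100}.
\end{equation}

\emph{Step 2: $b$ is almost superharmonic.} Now choose $r=\rho^{-1/1000}$ and $\ell=r^{1/20}$. Let $\mathsf b=a(h_\ell(x-\cdot))$. The expectation of the double commutator of the Hamiltonian with $\mathsf b$ and $\mathsf b^*$ is at most $C\ell^{-5}$. It is also at least $\langle b_x,\cH b_x\rangle+(\mu_{n+1}-\mu_n)\|b_x\|^2$. By (\ref{eq:mun}), $\langle b_x,\cH b_x\rangle\leq C\rho^{1-1/100}$, and then (\ref{eq:bG}) gives $\|\cH^{1/2}(b_x-\Gamma_x)\|^2\leq C\ell^{12}\rho$. By (\ref{eq:upper}) and Lemma \ref{lm:agmon}, $\nu_x-\mu_n\leq Cr^5$ outside a set of exponentially small probability. Since $\psi\geq0$, Lemma \ref{lm:GP} with $\Xi=(\Delta b_x)_+$ yields
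\[
\|(\Delta b_x)_+\|^2\leq C\ell\rho .
\]

\emph{Step 3: lower bound.} Fix $x_0$, regard $b$ as a function on $\bR^3$, and let $B_R$ be the ball of radius $R$ around $x_0$. Let $R_0=\ell^{-1/8}$. We add to $b$ the Newtonian potential of $\one_{B_{4R_0}}(\Delta b)_+$. The result $\tilde b\geq0$ is superharmonic in $B_{4R_0}$ for every $X$, and $\|\tilde b_x-b_x\|\leq CR_0^{-2}\rho^{1/2}$. Let $z_R(X)=\inf_{B_R}\tilde b(X)$. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, the $L^2$-average of $\tilde b-z_{4R}$ over $B_{2R}$ is at most $C(z_R-z_{4R})$. Hence, for every $X$ and $1\leq R\leq R_0$,
\[
(h_R*\tilde b^2)(x_0)-z_{4R}^2\leq C(z_R^2-z_{4R}^2).
\]
By (\ref{eq:ins}) and (\ref{eq:mun}), the first term has integral at least $\rho(1-CR^{-2})$ over $X$. Thus $d(R)=1-\|z_R\|^2/\rho\leq1$ obeys $d(R)\leq(1-c)d(4R)+CR^{-2}$. Iterating from $R_0$ down to $R_0^{1/2}$, we get $\|\tilde b_{x_0}\|^2\geq\rho(1-CR_0^{-c'})$ for some $c'>0$. Since $x_0$ is arbitrary, the lower bound follows.
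\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dens}]
Apply Lemma \ref{lm:agmon} with $U=0$, $\delta=\rho^{-\alpha_0}$, $r=\delta^{1/6}$ and both signs. Outside the exceptional sets, $|X(h_r(x-\cdot))-\rho|\leq4r\rho$ for all $x$, and therefore $|X(\ph)-\rho\int\ph|\leq Cr\rho\|\ph\|_{C^1}$. This proves the second claim, with $\alpha=\alpha_0/24$. For the first, write a unit vector in the range of $\Pi$ as $e^{-t\cH}\Phi$, with $t=\rho^{-\alpha}$, $\Phi=\Pi\Phi$ and $\|\Phi\|\leq e$. We argue as in (\ref{eq:trotter}), and use that $X(e^{t\Delta}(x,\cdot))\leq C\rho$ outside the exceptional sets.
\end{proof}

\section{The approximate ground state}\label{sec:S}

From now on, lengths are measured in a unit slightly shorter than the healing length. For a small $\beta>0$, depending only on $\alpha$ and $\kappa_1$, we set
\[
\mu=N^{-\beta},\qquad L=\mu^{-1/2}\max(1,g^{1/2}),\qquad\theta=\mu^{0.44},\qquad\epsilon(p)=\sqrt{|p|^4+16\pi a\rho\,p^2}.
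\]
Then $\rho\geq\mu^{-100}$. Either $8\pi a\rho=\mu$, or $8\pi a\rho<\mu$ and $L=\mu^{-1/2}$. In both cases
\begin{equation}\label{eq:lin}
\epsilon(p)\geq\mu^{1/2}|p|\qquad\text{for }p\in(2\pi/L)\bZ^3 .
\end{equation}
We use the notation
\[
\omega(x)=1+\frac1{|x|+a},\qquad\|K\|_*=\int\sup_{|y-x|\leq1}|K(y)|\,dx .
\]

Given a constant $m$, we call $X$ \emph{regular} if
\begin{equation}\label{eq:reg}
\Big|X(\ph)-\rho\int\ph\Big|\leq m\mu^2\rho\|\ph\|_{C^1},\qquad\#\{j:|x_j-x|\leq r\}\leq m(1+\rho r^2)
\end{equation}
for all $\ph$ supported in a unit ball, all $x$ and all $r\leq1$. Constants may depend on $m$. If we add or remove a point, or move $X$ by a distance $O(1/N)$, it stays regular with a larger $m$; we use this without comment. For regular $X$,
\begin{equation}\label{eq:sums}
\sum_j|K(x-x_j)|\leq C\rho\|K\|_*,\qquad\sum_{x_j\in B}a\,\omega(x-x_j)\leq C .
\end{equation}
The last sum is $O(\mu)$ if we omit the at most $2m$ points with $|x-x_j|\leq\rho^{-1/2}$.

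\begin{theorem}\label{thm:S}
Fix $q\in\bN$. There are a real, symmetric, translation invariant function $S$ of finite configurations, of class $W^{2,p}$ for all $p<\infty$, and numbers $e_n$, with the following properties. Let $D_j=\nabla_j-\nabla_jS$, $\cK=\sum_jD_j^*D_j$ and $s(x,X)=S(X+x)-S(X)$.
\begin{itemize}
\item[a)] $H_n-e_n=\cK+R$, where $R$ is a multiplication operator. If $\Psi$ is supported on regular configurations and $\|a_{x_1}\cdots a_{x_k}\Psi\|\leq C_k\rho^{k/2}$ for all $k\geq0$, then $\|R\Psi\|\leq N^{-q}$.
\item[b)] For regular $X$ we have $|s-h*s|\leq C$ and $|\nabla_js(x,X)|\leq K(x-x_j)$. Here $K=K_0+K_1$ with $0\leq K_0\lesssim a\omega^2\one_{|x|\leq1}$ and $\rho\|K_1\|_*\leq\theta$.
\item[c)] There is an even function $\sigma$ with $\rho\|\nabla\sigma\|_*\leq\theta$ and
\begin{equation}\label{eq:sigma}
p^2-2\rho\,p^2\hat\sigma(p)=\epsilon(p)+O(\mu^{0.9}|p|),
\end{equation}
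such that for regular $X$ we have $|\sum_j\nabla\sigma(x-x_j)|\leq\mu$ and
\begin{equation}\label{eq:major}
|\nabla_js(x,X)-\nabla_j\sigma(x-x_j)|\leq\sum_{I\subset X\setminus x_j}k_{|I|}(x,x_j,x_I).
\end{equation}
The $k_l\geq0$ are translation invariant, vanish for $l>C$, and satisfy $\sum_l\rho^{l+1}\int k_l(0,\cdot)\leq\mu^{0.57}$.
\item[d)] The numbers $e_n$ are continuous in $g$, and $|e_n|\leq N^{-8}$ for $g=N^{-10}$.
\end{itemize}
\end{theorem}

The proof is given in Section \ref{sec:con}. We record some consequences.

A quantity is \emph{negligible} if it is $O(N^{-q'})$, where $q'$ can be made arbitrarily large by increasing $q$ and $m$. Below, negligible quantities are only multiplied by powers of $N$ that do not depend on $q,m$. We fix $q,m$ so that all of them end up being $O(N^{-20})$.

For small $\beta$, Proposition \ref{prop:dens} applies to $\one(H_n-E_n\leq2)$. It gives (\ref{eq:corr}) in the new units, and the first condition in (\ref{eq:reg}). The latter implies the second condition for $r\geq\mu^{1/2}$. For $\rho^{-1/2}\leq r\leq\mu^{1/2}$, (\ref{eq:corr}) shows that a given ball of radius $r$ contains more than $l(2+\rho r^2)$ points with probability at most $C_lr^l$. By a union bound, the non-regular configurations are negligible on the range of $\one(H_n-E_n\leq2)$.

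Let $\Phi$ be a unit vector in this range, and let $\mathcal G$ be a set of regular configurations outside which $\Phi$ is negligible. A \emph{cutoff} for $\mathcal G$ is a smooth function $\zeta$ with the symmetries of $\mathcal G$, equal to one within distance $1/N$ of $\mathcal G$ and to zero beyond distance $3/N$, with two derivatives bounded by $N^C$. Since $\|\Delta\Phi\|\leq N^C$, an integration by parts shows that also $\nabla\Phi$ is negligible on $\{\zeta\neq1\}$. By part a),
\begin{equation}\label{eq:cut}
\cK\zeta\Phi=\zeta(H_n-e_n)\Phi+\text{negligible}.
\end{equation}
As $\cK\geq0$, the negative part of $E_n-e_n$ is negligible. Hence all the above applies to
\[
P_n=\one(H_n-e_n\leq1)\leq\one(H_n-E_n\leq2).
\]
That $P_n\neq0$ will only be shown in Section \ref{sec:proof}.

Finally, $\rho\|K\|_1\leq2\theta$ and $\rho\|K\|_2^2\leq\theta^2$. By Cauchy--Schwarz, (\ref{eq:sums}) and $K_0*K_0\lesssim a^2\omega$, there is a function $M$ with $\rho\|M\|_*\leq C\theta^2$ such that, for regular $X$ and all $\xi_j\geq0$,
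\begin{equation}\label{eq:KM}
\int_{|y-x|\leq1}\Big(\sum_jK(y-x_j)\xi_j\Big)^2dy\leq\sum_jM(x-x_j)\,\xi_j^2 .
\end{equation}
Translation invariance gives $\nabla_xs=-\sum_j\nabla_js$. Taking $\xi_j=1$, we obtain
\begin{equation}\label{eq:sL2}
\int_B\Big(|\nabla_xs|^2+\sum_jK(x-x_j)^2\Big)dx\leq C\theta^2 .
\end{equation}

\section{Condensation of low-energy states}\label{sec:flat}

By (\ref{eq:sL2}), $s$ varies little over unit distances. We need the same over the whole box. Let $s_h=h*s$, $\bar s(X)=L^{-3}\int s(x,X)dx$ and $\tilde s=s-\bar s$. We call $X$ \emph{flat} if it is regular and $|s_h(x,X)-s_h(y,X)|\leq A\theta$ for all $x,y$, where $A$ is a large constant. For flat $X$, Theorem \ref{thm:S} b) and (\ref{eq:sL2}) give
\begin{equation}\label{eq:flat}
|\tilde s|\leq C,\qquad\int_B|e^{\pm\tilde s}-1|^2dx\leq C\theta^2 .
\end{equation}
For fixed $x,y$, let $Z(X)=s_h(x,X)-s_h(y,X)$. On regular configurations,
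\begin{equation}\label{eq:Z}
|\nabla Z|\leq C\theta\rho^{-1/2},\qquad|Z(X+z)-Z(X)|\leq C\theta/\rho .
\end{equation}
Both bounds follow from $\|h*K\|_*\leq C\theta/\rho$. For the second, write the difference as $\int(h(x'-x)-h(x'-y))s(z,X+x')dx'$ and integrate along a segment from $x$ to $y$. In particular, flatness is stable under the same operations as regularity.

\begin{lemma}\label{lm:flat}
On the range of $P_n$, the configurations that are not flat are negligible.
\end{lemma}

\begin{proof}
Let $\mathcal F_R$ be the set of regular $X$ with $|s_h(x)-s_h(y)|\leq A\theta$ for $|x-y|\leq R$. For large $A$, $\mathcal F_1$ contains all regular $X$. Assume that $\mathcal F_R^c$ is negligible. We show the same for $R'=\min(R/(A\theta),L)$. This suffices, because $L$ is reached after $O(1/\beta)$ steps.

Fix $x,y$ with $|x-y|\leq R'$, and let $p(t)=\|\one_{\{Z\geq t\}}P_n\|$. Let $t\geq A\theta/4$ and fix $k\in\bN$. Let $\chi$ grow linearly from $0$ to $1$ on $[t,t+\theta/k]$ and be constant elsewhere. For a unit vector $\Phi=P_n\Phi$, set $\Psi=\chi(Z)\zeta\Phi$, where $\zeta$ is a cutoff for the regular configurations. By (\ref{eq:cut}) and (\ref{eq:Z}),
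\begin{equation}\label{eq:DPsi}
\|D\Psi\|^2=\operatorname{Re}\langle\chi(Z)^2\zeta\Phi,\cK\zeta\Phi\rangle+\|\zeta\Phi\nabla\chi(Z)\|^2\leq Cp(t)^2+\text{negligible}.
\end{equation}
Define $I_x(X)\geq0$ by $I_x^2=\int h(z-x)|a_z\Psi|^2dz$. By (\ref{eq:reg}), both $\|I_x\|^2$ and $\|I_y\|^2$ equal $\rho(1+O(\mu^2))\|\Psi\|^2$.

Up to a negligible error, it suffices to consider those $X$ with $X+z\in\mathcal F_R$ for some $z$. For them, $s(\cdot,X)$ has bounded oscillation on the ball of radius $2R'$ around $x$. Let $G_z=e^{s_h(y)-s(z)}a_z\Psi$, and let $\bar G$ be its mean over this ball. By the Sobolev inequality, the $L^2$-norm of $G-\bar G$ on the unit balls around $x$ and $y$ is at most $C\mathsf d(X)$, where $\mathsf d(X)^2=n\int|D_1\Psi(z,X)|^2dz$. With (\ref{eq:sL2}) we obtain
\[
I_x\geq e^{Z}(1-C\theta)|\bar G|-C\mathsf d,\qquad I_y\leq(1+C\theta)|\bar G|+C\mathsf d .
\]
If $\Psi(\cdot,X)\neq0$, then $Z(X)\geq A\theta/5$ by (\ref{eq:Z}). For large $A$ it follows that $(1+\theta)I_y\leq I_x+C\mathsf d$. Taking norms in $X$, we find $\theta\rho^{1/2}\|\Psi\|\leq C\|D\Psi\|+\text{negligible}$. By (\ref{eq:DPsi}),
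\[
p(t+\theta/k)\leq\rho^{-1/4}p(t)+\text{negligible}.
\]
Since $k$ is arbitrary, $p(A\theta/2)$ is negligible. We conclude by a union bound over $x,y$ in a fine net.
\end{proof}

\begin{prop}\label{prop:bec}
There is a linear map $\mathsf A$ on the range of $P_n$ such that, for all unit vectors $\Xi,\Xi'$ in this range and all unit balls $B$,
\[
\int_B\|a_y\Xi-\mathsf A\Xi\|^2dy\leq C\theta^2\rho,\qquad\langle\mathsf A\Xi,\mathsf A\Xi'\rangle=\rho\langle\Xi,\Xi'\rangle+O(\theta\rho).
\]
\end{prop}

\begin{proof}
Let $G_y=\one_{\rm flat}\,e^{-\tilde s}a_y\Xi$, and let $\mathsf A\Xi$ be its mean over $\Lambda$. By (\ref{eq:cut}) and (\ref{eq:flat}), $\int\|\nabla G_y\|^2dy\leq C$ and $\|\mathsf A\Xi\|^2\leq C\rho$. The Sobolev inequality on $\Lambda$ gives $\int_B\|G_y-\mathsf A\Xi\|^2\leq C$. The first claim now follows from (\ref{eq:flat}) and Lemma \ref{lm:flat}. The second follows from the first and $\int a_y^*a_y\,dy=n$.
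\end{proof}

\section{Removal of one excitation}\label{sec:rem}

\begin{prop}\label{prop:rem}
Let $(\lambda,k)$ be a joint eigenvalue of $H_n-e_n$ and the total momentum, with $N^{-5}\leq\lambda\leq\theta$. Then there are $p\in(2\pi/L)\bZ^3\setminus\{0\}$ and a joint eigenvalue $(\lambda',k-p)$ for $H_{n-1}-e_{n-1}$ such that
\[
|\lambda'+\epsilon(p)-\lambda|\leq\mu^{0.05}\epsilon(p).
\]
\end{prop}

\begin{proof}
Let $\Phi$ be a normalized joint eigenvector. Since $\lambda\geq N^{-5}$, we may omit negligible errors. Let $\zeta(X)$ be a cutoff for the flat configurations of $n-1$ points. We define
\[
G_x=\zeta e^{-\tilde s}a_x\Phi,\qquad w_x=e^{2\tilde s(x,X)},\qquad t_j(x)=\nabla_j\tilde s(x,X),\qquad\sD_j=D_j-\nabla_j\bar s .
\]
Here $\nabla$ and $\Delta$ act on $x$, while $D_j$ and $\sD_j$ act on the $n-1$ points of $X$ and commute with convolutions in $x$. Norms of functions of $(x,X)$ refer to $L^2(\Lambda\times\Lambda^{n-1})$. After adding the constant $L^{-3}\|K\|_1$ to $K$, we have $|t_j(x)|\leq K(x-x_j)$. Moreover
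\begin{equation}\label{eq:sbar}
\sum_j|\nabla_j\bar s|^2\leq C\theta^2/N .
\end{equation}

Let $\Upsilon_y=\sqrt n\,(D_1\Phi)(y,\cdot)$, restricted to regular configurations. We have $e^{\tilde s}\nabla G=\Upsilon$. Likewise, $e^{\tilde s}\sD_jG$ is $\sqrt n$ times the derivative $D\Phi$ in the variable $x_j$. By (\ref{eq:cut}), $\|\Upsilon\|^2=\lambda$. Using the symmetry of $\Phi$ together with (\ref{eq:KM}) and (\ref{eq:sums}), we get
\begin{equation}\label{eq:basic}
c\lambda\leq\|\nabla G\|^2\leq C\lambda,\qquad\iint h(x-y)\|t(y)\cdot\sD G_x\|^2dx\,dy\leq C\theta^2\lambda .
\end{equation}
The eigenvalue equation (\ref{eq:cut}) states that, for all $Y$,
\begin{equation}\label{eq:weak}
\mathfrak q_w(Y,G):=\langle\nabla Y,w\nabla G\rangle+\langle\sD Y,w\sD G\rangle-\lambda\langle Y,wG\rangle=0 .
\end{equation}
Let $\mathfrak q$ be the same form with $w$ replaced by $1$, and let $\cT=2\nabla s\cdot\nabla+2t\cdot\sD$. Then $\mathfrak q_w(Y,Y')=\mathfrak q(wY,Y')-\langle wY,\cT Y'\rangle$. Thus (\ref{eq:weak}) is equivalent to
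\begin{equation}\label{eq:weak2}
\mathfrak q(Y,G)=\langle Y,\cT G\rangle .
\end{equation}

\emph{Step 1: a mixed derivative bound.} We insert $Y_x=\int h(x-y)w_y(G_x-G_y)dy$ in (\ref{eq:weak}). We have $\|Y\|+\|\nabla Y\|\leq C\lambda^{1/2}$ and, by symmetrization in $x,y$, $\langle Y,wG\rangle\leq C\lambda$. The same symmetrization gives
\[
\langle\sD Y,w\sD G\rangle=\int h(x-y)w_xw_y\Big[\tfrac12|\sD(G_x-G_y)|^2+2\overline{(G_x-G_y)}\;t(y)\cdot\sD G_x\Big]dx\,dy\,dX .
\]
The last term is $O(\theta\lambda)$ by (\ref{eq:basic}). Therefore
\begin{equation}\label{eq:mixed}
\iint h(x-y)\|\sD(G_x-G_y)\|^2dx\,dy\leq C\lambda .
\end{equation}

\emph{Step 2: $\nabla G$ has low energy and low momentum.} Let $G'=h*G$ and $G''=G-G'$. We claim that
\begin{equation}\label{eq:TG}
\|\cT G'\|+\|h*\cT G\|\leq C\theta\lambda^{1/2}.
\end{equation}
The terms with $\nabla s$ are bounded by (\ref{eq:sL2}), and $t\cdot\sD G'$ by (\ref{eq:basic}). In $\int h(x-y)\,t(y)\cdot\sD G_y\,dy$ we write $G_y=G_x+(G_y-G_x)$. For the first part we use (\ref{eq:basic}), and for the second (\ref{eq:sL2}) and (\ref{eq:mixed}). This proves (\ref{eq:TG}).

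By (\ref{eq:weak2}), $\mathfrak q(Y,G')=\langle Y,h*\cT G\rangle$. Hence $\mathfrak q_w(G'',G'')=\langle wG'',\cT G'-h*\cT G\rangle$. Since $\|G''\|^2\leq C\lambda$ and $\lambda\leq\theta$, we get $\|\nabla G''\|^2\leq C\theta\lambda$. Choosing instead $Y=-\Delta G'$, we get
\[
\|\Delta G'\|^2+\|\sD\nabla G'\|^2\leq C\theta\lambda .
\]
By (\ref{eq:sbar}) we may replace $\sD$ by $D$. Theorem \ref{thm:S} a) applies to $\nabla G'_x$, since it is dominated by a local average of $|a_y\Phi|$. Thus the expectation of $H_{n-1}-e_{n-1}-\Delta$ in $\nabla G'$ is at most $C\theta\lambda$.

Let $\Pi_0=\one(0<|p|\leq1)\otimes P_{n-1}$, with $p=-i\nabla$, and let $\Upsilon'=\Pi_0\nabla G$. Functions with $|p|\leq1$ satisfy $\int\sup_{|y-x|\leq1}|Y_y|^2dx\leq C\int|Y_x|^2dx$. With (\ref{eq:flat}) we conclude that
\begin{equation}\label{eq:low}
\|\nabla G-\Upsilon'\|+\|\Upsilon-\Upsilon'\|\leq C(\theta\lambda)^{1/2},\qquad\|\Upsilon'\|^2\geq c\lambda .
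\end{equation}

\emph{Step 3: the Bogoliubov dispersion.} Let $\Xi=\Pi_0\Xi$ be a unit vector. We write $\simeq$ for equality up to $O(\mu^{0.57}\lambda^{1/2})$; note that $\theta^{3/2}=\mu^{0.66}$. Put $Y=\Xi$ in (\ref{eq:weak2}). Since $\Xi$ has mean zero in $x$, we may replace $G$ by $G-\bar G$ in all terms containing $\nabla_j\bar s$, where $\bar G$ is the mean over $\Lambda$. By (\ref{eq:basic}) and (\ref{eq:mixed}), $\|G-\bar G\|+\|\sD(G-\bar G)\|\leq CL\lambda^{1/2}$. So by (\ref{eq:sbar}) these terms are $O(LN^{-1/2}\lambda^{1/2})\simeq0$, and
\begin{equation}\label{eq:tested}
\langle\Xi,(H_{n-1}-e_{n-1}+p^2-\lambda)G\rangle\simeq2\langle\Xi,\nabla s\cdot\nabla G\rangle+2\sum_j\langle\Xi,\nabla_js\cdot\sD_jG\rangle .
\end{equation}
On the right, $X$ is restricted to the support of $\zeta$.

In the first term, $\|\Xi\nabla s\|\leq C\theta$, so by (\ref{eq:low}) we may replace $\nabla G$ by $\Upsilon'$. By Theorem \ref{thm:S} c) and (\ref{eq:corr}), the expectation of $|\nabla s(x,\cdot)|$ is at most $C\mu^{0.57}$ in every unit vector of the range of $P_{n-1}$. By Cauchy--Schwarz, the first term is $\simeq0$.

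By the symmetry of $\Phi$, the second term equals
\begin{equation}\label{eq:second}
2\iint\big\langle a_y\Xi_x,\ e^{-\tilde s(x,\,\cdot+y)}\,\nabla_ys(x,\cdot+y)\cdot a_x\Upsilon_y\big\rangle\,dx\,dy .
\end{equation}
We make four replacements in (\ref{eq:second}).

First, we replace $\Upsilon$ by $\Upsilon'$. The canonical commutation relations and (\ref{eq:corr}) give
\[
\int dy\,\Big\|\int K(x-y)\,a_x^*|a_y\Xi_x|\,dx\Big\|^2\leq C\big(\rho\|K\|_2^2+\rho^2\|K\|_1^2\big)\leq C\theta^2 .
\]
By (\ref{eq:low}), the error is $O(\theta^{3/2}\lambda^{1/2})$.

Second, we replace $\nabla_ys$ by $\nabla_y\sigma(x-y)$. Now (\ref{eq:corr}) applies to both $\Xi_x$ and $\Upsilon'_y$. By (\ref{eq:major}) and Cauchy--Schwarz, the error is at most
\[
C\sum_l\rho^{l+1}\int k_l(x,y,z)\,\|\Xi_x\|\,\|\Upsilon'_y\|\,dx\,dy\,dz\leq C\mu^{0.57}\lambda^{1/2}.
\]

Third, we replace $e^{-\tilde s}$ by $1$, using (\ref{eq:flat}) and the local bound on $\sup_x|a_y\Xi_x|$. By Lemma \ref{lm:flat} we may then drop the restriction on the configuration.

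Fourth, we replace $\langle a_y\Xi_x,a_x\Upsilon'_y\rangle$ by $\rho\langle\Xi_x,\Upsilon'_y\rangle$, using Proposition \ref{prop:bec}. Summing over pairs of unit cells for $x$ and $y$, we see that the last two errors are at most $C\theta\rho\|\nabla\sigma\|_*\lambda^{1/2}\leq C\theta^2\lambda^{1/2}$.

Thus (\ref{eq:second}) is $\simeq\langle\Xi,2\rho p^2\hat\sigma(p)G\rangle$. Since $\Xi$ was arbitrary, (\ref{eq:tested}), (\ref{eq:sigma}) and (\ref{eq:low}) yield
\[
\big\|(H_{n-1}-e_{n-1}+\epsilon(p)-\lambda)\Pi_0G\big\|\leq C\mu^{0.57}\big\|\,|p|\,\Pi_0G\big\|\neq0 .
\]
The function $G$ has total momentum $k$, because $\zeta$ and $\tilde s$ are translation invariant. We expand $\Pi_0G$ in plane waves in $x$ and in joint eigenvectors in $X$. At least one component satisfies $|\lambda'+\epsilon(p)-\lambda|\leq C\mu^{0.57}|p|$, and the claim follows from (\ref{eq:lin}).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

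Let $\epsilon_0=\min_{p\neq0}\epsilon(p)$, so that $N^{-1}\leq\epsilon_0\leq C\mu$.

\begin{lemma}\label{lm:gap}
The operator $H_n-e_n$ has exactly one eigenvalue below $\epsilon_0/2$, counted with multiplicity, and $|E_n-e_n|<N^{-5}$.
\end{lemma}

\begin{proof}
The negative part of $E_{n-1}-e_{n-1}$ is negligible. Hence Proposition \ref{prop:rem} excludes eigenvalues of $H_n-e_n$ in $[N^{-5},\epsilon_0/2]$, for every $g$ in (\ref{eq:range}). At fixed $n$ and $N$, the eigenvalues are continuous in $g$, by Theorem \ref{thm:S} d). So the number of eigenvalues below $N^{-5}$ does not depend on $g$. For $g=N^{-10}$ it is one, because $0\leq E_n\leq CN^{-9}$, $|e_n|\leq N^{-8}$, and the second eigenvalue of $H_n$ is at least $(2\pi/L)^2$.
\end{proof}

Let $(\lambda,k)$ be a joint eigenvalue for $H_N-E_N$ with $0<\lambda\leq\theta/2$. We apply Proposition \ref{prop:rem} with $n=N,N-1,\dots$, as long as the eigenvalue of $H_n-e_n$ is at least $N^{-5}$. Each step lowers the eigenvalue by at least $\epsilon_0/2\geq\mu^{1/2}/L$. So there are at most $L\mu^{-1/2}\leq N^{1/2}$ steps, and (\ref{eq:range}) remains valid. By Lemma \ref{lm:gap}, the process ends at a ground state, which has momentum zero. The removed momenta $p_i$ therefore satisfy
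\[
k=\sum_ip_i,\qquad\lambda=\big(1+O(\mu^{0.05})\big)\sum_i\epsilon(p_i).
\]
We now return to the unit torus. The dispersion becomes $(|p|^4+2gp^2)^{1/2}$, and the energy threshold becomes $L^2\theta/2\geq g\mu^{-1/2}$. With $g=8\pi\mathfrak aN^\kappa$ and $\eps=\min(\beta/20,\kappa)$, this proves part a).

For part b), let $\tau_1\leq\tau_2\leq\dots$ be the eigenvalues of $\sum_{p\in\Lambda_+^*}|p|a_p^*a_p$. They have finite multiplicity and tend to infinity. Let $\lambda_j(g)$ be the $j$-th eigenvalue of $(2g)^{-1/2}L^2(H_N-E_N)$. Choose $0<d<1$ so that no $\tau_i\neq\tau_j$ lies within $3d$ of $\tau_j$. What we have just proved holds uniformly for $1\leq g\leq N^{\kappa_1}$. It shows that
\begin{equation}\label{eq:cluster}
\lambda_j(g)\leq\tau_j+1\quad\Longrightarrow\quad\min_i|\lambda_j(g)-\tau_i|\leq C_j(N^{-\eps}+g^{-1}).
\end{equation}
A fixed value $g=g_0$ corresponds to the Gross--Pitaevskii regime. There we use \cite[Theorem 1.1]{BBCS2}, whose proof compares eigenvalues with the same index. It states that the $j$-th eigenvalue of $L^2(H_N-E_N)$ converges, as $N\to\infty$, to the $j$-th eigenvalue of $\sum_p(|p|^4+2g_0p^2)^{1/2}a_p^*a_p$. We take first $g_0$ and then $N$ large. Then $|\lambda_j(g_0)-\tau_j|<d$, and the error in (\ref{eq:cluster}) is less than $d$ for all $g\geq g_0$. Being continuous in $g$, $\lambda_j(g)$ stays within distance $d$ of $\tau_j$ up to $g=8\pi\mathfrak aN^\kappa$. At this value, (\ref{eq:cluster}) gives $\lambda_j=\tau_j+O(N^{-\eps})$. The $j$-th eigenvalue of $\sum_p\epsilon_N(p)a_p^*a_p$ is $c_N\tau_j(1+O(N^{-\kappa}))$, so part b) follows. \qed

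\section{Analysis of the approximate ground state}\label{sec:con}

In this section we prove Theorem \ref{thm:S}. With $\mathcal V=\sum_{i<j}v(x_i-x_j)$ we have
\[
H_n=\cK-\mathcal L(S),\qquad\mathcal L(S)=\Delta S+|\nabla S|^2-\mathcal V .
\]
So $\mathcal L(S)$ must be almost a function of $n$ alone. We take $S=J+Q+F$. The term $J$ solves the few-body problem at short distances, $F$ is a smooth long-range functional of the density, and $Q$ corrects the interplay of the two.

The construction depends on integers $k_0\gg d_0\gg1$, on which constants may depend. We set
\[
\delta=\frac1{1000\,d_0},\qquad\rho'=\mu^{-\delta}\rho,\qquad\gamma=\rho'a\leq\mu^{1-\delta},\qquad\eta=\mu^{0.45}.
\]

\subsection{Polynomials and weights}

A \emph{polynomial} is a function $F(X)=\sum_{I\subset X}F_{|I|}(x_I)$ with finitely many symmetric, translation invariant kernels $F_k$. Constant kernels, and in particular those of degree $k\leq1$, only contribute a function of $n$. The Laplacian acts on each kernel separately, and
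\begin{equation}\label{eq:prod}
(\nabla F\cdot\nabla F')_k=\sum_{I\cup I'=\{1,\dots,k\}}\ \sum_{i\in I\cap I'}\nabla_iF_{|I|}(x_I)\cdot\nabla_iF'_{|I'|}(x_{I'}).
\end{equation}
For a kernel $E$, let $\|E\|_*$ be the integral over $x_2,\dots,x_k$ of the supremum of $|E|$ on the unit ball around $(x_1,\dots,x_k)$. If $E$ and $E'$ share at least one variable, then $\|EE'\|_*\leq C\|E\|_*\|E'\|_*$.

Given $k\geq2$ points, let $\Omega=\omega_1\geq\dots\geq\omega_{k-1}$ be the values of $\omega$ on the edges of a minimal spanning tree. We need two facts.
\begin{itemize}
\item[i)] On any spanning tree, the $i$-th largest value of $\omega$ is at most $\omega_i$.
\item[ii)] For any numbering of the points, the numbers $\max_{i<l}\omega(x_i-x_l)$, $l=2,\dots,k$, are comparable, after reordering, with $\omega_1,\dots,\omega_{k-1}$.
\end{itemize}
To see both, join two points when $\omega\geq t$. The number of $\omega_i\geq t$ is $k$ minus the number of components, and $\omega\geq t/k$ for any two points of one component. We define
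\[
T=\prod_{i\geq1}(1+\gamma\omega_i),\qquad W=\gamma\prod_{i\geq2}(1+\gamma\omega_i),
\]
so that $\Omega W$ is comparable with $\min(1,\gamma\Omega)T$. We use ii), numbering $I\cap I'$ first, and the bound $1+\gamma\omega\leq3\rho'$. This gives
\begin{equation}\label{eq:TT}
T(x_I)\,T(x_{I'})\leq C\rho'^{\,(|I\cap I'|-1)_+}\,T(x_{I\cup I'}).
\end{equation}
In the same way, $T^0=\prod_ia\omega_i$ satisfies $T^0(x_I)T^0(x_{I'})\leq CT^0(x_{I\cup I'})$ if $I\cap I'\neq\emptyset$.

We shall also average weights. For $p\leq3$, a Gaussian average of $\omega^p$ on the scale $r$ is $\lesssim\min(\omega,1+1/r)^p$. The edge vectors of a spanning tree can be used as coordinates, and a Gaussian on $\bR^{3k}$ is dominated by a product of Gaussians in these coordinates. Hence products over the edges of a tree may be averaged factor by factor.

\subsection{Analysis of the few-body problem}

\begin{lemma}\label{lm:few}
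Let $\Sigma$ be a function on $\Lambda^k$ with $|\Sigma|\leq C$ and $|\nabla\Sigma|\leq C\Omega$. Let $\mathcal W=\omega_{k-1}^\nu\prod_{i\geq2}(b+\omega_i)$, with $\nu\in\{0,1\}$ and $b\geq0$. If
\[
(1-\Delta-\nabla\Sigma\cdot\nabla)u=r,\qquad|r|\leq\Omega^2\,\mathcal W\,E,
\]
then $|u|+|\nabla u|/\Omega\lesssim\mathcal W\tilde E$, where $\tilde E(x)=\sup_{x'}e^{-|x-x'|/C}E(x')$.
\end{lemma}

\begin{proof}
The operator $\Delta+\nabla\Sigma\cdot\nabla=e^{-\Sigma}\operatorname{div}e^\Sigma\nabla$ is a weighted Laplacian whose weight is bounded above and below. Its heat kernel on $\bR^{3k}$ is therefore at most $Ct^{-3k/2}e^{-|x-x'|^2/Ct}$, see \cite{SC}. Thus $|u|$ is at most $C\tilde E\int_0^\infty e^{-t/2}A_t\,dt$, where $A_t$ is a Gaussian average of $\Omega^2\mathcal W$ on the scale $t^{1/2}$.

Let $x_i,x_j$ be two points of $x$ at maximal distance. We have $\omega_{k-1}(x')\leq C\omega(x'_i-x'_j)$ for all $x'$, and the two sides are comparable at $x'=x$. We separate this factor by H\"older's inequality with exponents $3$ and $3/2$, and bound the rest by a sum over spanning trees with one marked edge. Averaging and using i), we get $A_t\lesssim\min(\Omega,1+t^{-1/2})^2\mathcal W$. The integral over $t$ costs a logarithm, which proves the bound on $u$.

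On a ball of radius $c/\Omega$ all weights are essentially constant. The interior $W^{2,p}$ estimate \cite[Theorem 9.11]{GT} on this ball gives $|\nabla u|\leq C(\Omega\sup|u|+\Omega^{-1}\sup|r|)$ at its center.
\end{proof}

For $k\leq k_0$, let $\Sigma_k$ solve $\mathcal L(\Sigma_k)=\Sigma_k$ on $\Lambda^k$, that is, $\Delta e^{\Sigma_k}=(\mathcal V+\Sigma_k)e^{\Sigma_k}$. The function $0$ is a supersolution and $-(1-\Delta)^{-1}\mathcal V\geq-C$ is a subsolution. So there is a solution with $-C\leq\Sigma_k\leq0$, and it is unique by the maximum principle. Since $\mathcal V\leq C\Omega^2$, the interior estimate gives $|\nabla\Sigma_k|\leq C\Omega$. Let $J$ be the polynomial of degree $k_0$ that equals $\Sigma_k$ on configurations of $k\leq k_0$ points. Then $\mathcal L(J)=J$ in all degrees up to $k_0$. Moreover $|J_k|\leq C$ and $|\nabla J_k|\leq C\Omega$.

\begin{lemma}\label{lm:J}
For $2\leq k\leq k_0$,
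\begin{equation}\label{eq:J}
\Omega|J_k|+|\nabla J_k|\lesssim\omega_{k-1}\,T^0\,e^{-\operatorname{diam}(x)/C}.
\end{equation}
Furthermore, $\mu_0:=-\rho\int J_2$ satisfies $|\mu_0-8\pi a\rho|\lesssim a^2\rho$.
\end{lemma}

\begin{proof}
By (\ref{eq:prod}), the equation in degree $k$ reads
\[
\big(1-\Delta-\nabla(2\Sigma_k-J_k)\cdot\nabla\big)J_k=\sum_{I,I'}\nabla J_{|I|}(x_I)\cdot\nabla J_{|I'|}(x_{I'})-v\,\delta_{k,2}.
\]
The sum runs over intersecting proper subsets that cover $\{1,\dots,k\}$. One of $x_I,x_{I'}$ has at least half the diameter of $x$. Also $v\leq Ca\omega^3$. By induction, the right side is therefore $\lesssim\Omega\,\omega_{k-1}T^0e^{-\operatorname{diam}/C}$. Lemma \ref{lm:few} with $\nu=1$ and $b=0$ gives (\ref{eq:J}).

In the relative coordinate, $2\Delta e^{J_2}=(v+J_2)e^{J_2}$. We integrate this against $1-u_1$. By (\ref{eq:ur}) and $|J_2|\lesssim a\omega e^{-|x|/C}$, the second claim follows.
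\end{proof}

\subsection{Analysis of the corrector}

The long-range part is best described by Wick polynomials with respect to the Poisson process of density $\rho$, see \cite{LP}. For a symmetric kernel $f_d$, define $\sW(f_d)$ by linearity and
\[
\sum_{d\geq0}\sW(\ph^{\otimes d})(X)=e^{-\rho\int\ph}\prod_j(1+\ph(x_j)).
\]
The following rules are read off from this generating function. The polynomial $\sW(f_d)$ has kernels $\frac{(-\rho)^l}{l!}\int f_d$, where $l$ variables are integrated out. Conversely, a kernel $F_k$ has Wick kernels $\frac{\rho^l}{l!}\int F_k$. Adding a point $x$ changes $\sW(f_d)$ by $\sW(f_d(x,\cdot))$, and $\Delta\sW(f_d)=\sW(\Delta f_d)$. If $F,F'$ have Wick kernels $f,f'$, then $\nabla F\cdot\nabla F'$ has Wick kernels
\begin{equation}\label{eq:wick}
\sum_{I\cup I'=\{1,\dots,d\}}\ \sum_{l\geq0}\frac{\rho^l}{l!}\int_{\Lambda^l}\nabla f(x_I,y)\cdot\nabla f'(x_{I'},y)\,dy ,
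\end{equation}
where the gradients act on the $|I\cap I'|+l$ shared variables.

We use the norms
\[
\|f_d\|_\eta=\sum_{I\subset\{1,\dots,d\}}\Big\|\prod_{i\in I}(\eta\nabla_i)f_d\Big\|_*,\qquad[F]=\max_{d\geq1}\rho^{d-1}\|f_d\|_\eta,\qquad\tn F=\max_{d\geq2}\rho^{d-1}\|\nabla f_d\|_\eta .
\]
By the Leibniz rule, a term of (\ref{eq:wick}) with $i$ shared variables has norm $[\,\cdot\,]$ at most $C\rho^{1-i}\tn F\,\tn{F'}$. For regular $X$,
\begin{equation}\label{eq:Wbd}
|\sW(f_d)(X)|\leq C(\mu\rho)^dL^3\|f_d\|_\eta .
\end{equation}
To see this, write the generating function as $\exp\big(X(\ph)-\rho\int\ph-\frac12X(\ph^2)+\dots\big)$. So $\sW(f_d)$ is a sum over partitions of the variables. By (\ref{eq:reg}), each singleton costs $C\mu\rho$ per unit cell and at most one derivative $\eta\nabla$. Each larger block costs $C\rho\leq C(\mu\rho)^2$. The same argument applies if some variables of $f_d$ are held fixed.

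For polynomials with kernels of degree $2\leq k\leq k_0$, let
\[
\|Q\|_{(1)}=\max_k\rho'^{\,k-1}\Big\|\frac{|Q_k|+|\nabla Q_k|/\Omega}W\Big\|_*,\qquad\|Q\|_{(0)}=\max_k\rho'^{\,k-1}\Big\|\frac{Q_k}{\Omega^2W}\Big\|_* .
\]
Let $\sM$ denote convolution of all kernels with $h_\eta$ in every variable.

\begin{lemma}\label{lm:Q}
Let $F$ have degree at most $d_0$ and $\tn F\leq\mu^{0.46}$. The equation
\begin{equation}\label{eq:Q}
(1-\Delta-2\nabla J\cdot\nabla)Q=(1-\sM)(J+Q)+2\nabla J\cdot\nabla F+\nabla Q\cdot\nabla(Q+2F),
\end{equation}
imposed in the degrees $2,\dots,k_0$, has a unique solution with $\|Q\|_{(1)}\leq\theta$. It satisfies $\|Q\|_{(1)}\lesssim\eta$, and it is Lipschitz in $F$ with constant $\lesssim\mu^{-0.001}$. Moreover, for every polynomial $Q'$ of the same degrees,
\begin{equation}\label{eq:MQ}
[\sM Q']\lesssim\gamma\|Q'\|_{(1)},\qquad[\sM(J-J_2)]\lesssim(\gamma/\eta)^2\leq\mu^{1.09}.
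\end{equation}
\end{lemma}

\begin{proof}
The kernels of $F$ satisfy $\rho'^{\,k-1}\|\nabla F_k\|_*\leq C\mu^{-0.001}\tn F$. By (\ref{eq:J}), $\Omega|J_k|+|\nabla J_k|\lesssim\rho'^{\,1-k}\Omega^2We^{-\operatorname{diam}/C}$. From (\ref{eq:prod}) and (\ref{eq:TT}) we obtain
\[
\|\nabla J\cdot\nabla Q'\|_{(0)}\lesssim\|Q'\|_{(1)},\qquad\|\nabla Q\cdot\nabla Q'\|_{(0)}\leq C\|Q\|_{(1)}\|Q'\|_{(1)} .
\]
The same bounds hold with $F$ in place of $Q'$ and $\mu^{-0.001}\tn F$ in place of $\|Q'\|_{(1)}$.

The operator on the left of (\ref{eq:Q}) is triangular in the degree, with diagonal entries $1-\Delta-2\nabla\Sigma_k\cdot\nabla$. By Lemma \ref{lm:few} with $\nu=0$ and $b=1/\gamma$, its inverse has norm $\lesssim1$ from $\|\cdot\|_{(0)}$ to $\|\cdot\|_{(1)}$. Next,
\[
\|(1-\sM)J\|_{(0)}\lesssim\eta,\qquad\|(1-\sM)Q\|_{(0)}\lesssim\eta\|Q\|_{(1)} .
\]
Where $\Omega\leq c/\eta$, this follows from the gradient bounds. Elsewhere we bound the kernel and its average separately, and use $1\leq C\eta\Omega$. The contraction principle now gives the assertions on $Q$. Finally, the averages of $W$ and $\rho'^{\,k-1}T^0$ on the scale $\eta$ are $\lesssim\gamma$ and $\lesssim(\gamma/\eta)^{k-1}$, respectively. This proves (\ref{eq:MQ}).
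\end{proof}

If $Q$ solves (\ref{eq:Q}), then
\begin{equation}\label{eq:LS}
\mathcal L(J+Q+F)=\Delta F+|\nabla F|^2+\sM(J+Q)+R',
\end{equation}
where $R'$ consists of the kernels of degree greater than $k_0$ of $\nabla(J+Q)\cdot\nabla(J+Q+2F)$.

\subsection{Analysis of the long-range part}

Let $\tilde\epsilon(p)=(|p|^4+2\mu_0p^2)^{1/2}$. We write $\tilde\epsilon(p)=p^2+2p^2\hat u(p)$, with
\begin{equation}\label{eq:yuk}
\hat u(p)=\int_0^{2\mu_0}\frac{d\nu(z)}{p^2+z},\qquad d\nu(z)=\frac1{2\pi}\sqrt{\frac{2\mu_0-z}z}\,dz .
\end{equation}
Since $J_2\leq0$, the function $\phi=-\rho\,\sM J_2/\mu_0$ is a probability density. We set $\sigma=-\rho^{-1}u*\phi$, omitting the zero mode.

The kernel $Y_z$ of $(p^2+z)^{-1}$ on $\Lambda$ satisfies $|\nabla^lY_z(x)|\leq C|x|^{-1-l}e^{-c\sqrt z|x|}$ for $l=1,2$. With (\ref{eq:J}), this gives $\|\nabla Y_z*\phi\|_\eta\lesssim\eta^{-1}+\min(z^{-1/2},L)$ and $\|\nabla Y_z-\nabla Y_z*\phi\|_1\lesssim1$. Integrating over $z$, we find
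\begin{equation}\label{eq:ubd}
\tn\sigma\lesssim\min(\mu^{1/2},\mu_0L),\qquad\|\nabla u-\nabla u*\phi\|_1\lesssim\mu_0 .
\end{equation}
Together with Lemma \ref{lm:J}, the second bound implies (\ref{eq:sigma}).

By (\ref{eq:yuk}), $\tilde\epsilon-p^2$ is a Bernstein function of $p^2$. Therefore $e^{-t\tilde\epsilon}$ is an average of heat semigroups $e^{\tau\Delta}$ over random times $\tau\geq t$. The mean of $\tau^{-1/2}$ is $C\int_0^\infty e^{-t\tilde\epsilon(k)}dk\leq C\min(t^{-1/2},\mu_0^{-1/2}t^{-1})$. The gradient of the heat kernel has $L^1(\Lambda)$-norm at most $C\tau^{-1/2}e^{-\tau/L^2}$. So the corresponding norm for $e^{-t\tilde\epsilon}$ has time integral $\lesssim\min(L,\mu_0^{-1/2})\leq C\mu^{-1/2}$. Consequently, the equation $\sum_i\tilde\epsilon(p_i)f_d=r_d$ can be solved modulo constants, with
\begin{equation}\label{eq:res}
\|\nabla f_d\|_\eta\lesssim\mu^{-1/2}\|r_d\|_\eta .
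\end{equation}
Note that the volume enters (\ref{eq:res}) only through a logarithm.

\begin{lemma}\label{lm:F}
There is $F=\sum_{d=2}^{d_0}\sW(f_d)$ with $\tn F\lesssim\mu^{1/2}$ and $\tn{f_2-\sigma}\lesssim\mu^{0.58}$, such that the Wick kernels of $\Delta F+|\nabla F|^2+\sM(J+Q)$ of degree at most $d_0$ are constant. Here $Q=Q[F]$ is given by Lemma \ref{lm:Q}.
\end{lemma}

\begin{proof}
Let $f'_2=f_2-\sigma$, and $f'_d=f_d$ for $d\geq3$. We sort the terms of Wick degree $d$ into four groups.

The first group consists of $\Delta f'_d$ and the terms of (\ref{eq:wick}) in which $\sigma$ and $f'_d$ share exactly one variable, which is integrated. It is the Fourier multiplier
\[
-\sum_ip_i^2\big(1+2\hat u\hat\phi(p_i)\big)=-\sum_i\tilde\epsilon(p_i)+2\sum_ip_i^2\,\hat u(1-\hat\phi)(p_i)
\]
applied to $f'_d$. Call the contribution of the last sum $\cE^{(1)}$. By (\ref{eq:ubd}), $[\cE^{(1)}]\lesssim\mu_0\tn{F-\sW(\sigma)}$.

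The second group consists of $\Delta\sigma+\sM J_2$ and the corresponding term with two factors $\sigma$. It has Fourier transform $2\rho^{-1}p^2\hat u^2\hat\phi(\hat\phi-1)$, because $2p^2(\hat u+\hat u^2)=\mu_0$. Call it $\cE^{(2)}$. By (\ref{eq:ubd}), $[\cE^{(2)}]\lesssim\mu_0\mu^{1/2}$.

The third group, $\mathcal N_d$, contains all other terms with exactly one shared variable. Each of them involves either only kernels of degree less than $d$, or the pair $f'_2,f'_d$.

The fourth group, $\cE^{(3)}$, consists of $\sM(J-J_2+Q)$ and the terms with at least two shared variables. The latter carry a factor $1/\rho$.

With $\cE[F]=\cE^{(1)}+\cE^{(2)}+\cE^{(3)}$, we have to solve, modulo constants,
\begin{equation}\label{eq:F}
\sum_i\tilde\epsilon(p_i)f'_d=\mathcal N_d+\cE_d,\qquad d=2,\dots,d_0,
\end{equation}
together with $\cE=\cE[F]$. First let $\cE$ be given, with $[\cE]\leq\mu^{1.08}$. By (\ref{eq:res}) and the contraction principle, the quadratic equation for $f'_2$ has a unique solution with $\tn{f'_2}\leq\mu^{0.57}$, and in fact $\tn{f'_2}\lesssim\mu^{0.58}$. The equations for $d=3,\dots,d_0$ are then linear, and we solve them in turn by Neumann series. We obtain $F$ with $\tn F\lesssim\mu^{1/2}$, and $F$ is Lipschitz in $\cE$ with constant $\lesssim\mu^{-1/2}$.

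By Lemma \ref{lm:Q} and the bounds above, $[\cE[F]]\lesssim\mu^{1.09}$, and $\cE[F]$ is Lipschitz in $F$ with constant $\lesssim\mu^{0.99}$. The composition of the two maps is therefore a contraction of the ball $[\cE]\leq\mu^{1.08}$. Its fixed point gives $F$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:S}}

Let $S=J+Q+F$. We define $-e_n$ as the contribution to (\ref{eq:LS}) of the constant Wick kernels in Lemma \ref{lm:F}. Then $-R$ is the sum of $R'$ and of the Wick terms of degree greater than $d_0$ in $|\nabla F|^2+\sM(J+Q)$.

\emph{Part a).} By (\ref{eq:Wbd}), these Wick terms are at most $CN\mu^{d_0}$ on regular configurations. We choose $d_0$ so that this is $o(N^{-q})$. By (\ref{eq:TT}), the kernels of $R'$ obey $|R'_k|\lesssim a^{-2}\rho'^{\,1-k}TE$, with $\|E\|_*\leq1$ and $k_0<k<2k_0$. Fix a product of $k$ unit cells, and consider the sum of $T(x_I)$ over the tuples in it. We expand its square according to the number $l$ of common points. The integral of $T$ over a product of unit cells is bounded. So by (\ref{eq:TT}), the second moment in the state $\Psi$ is at most $C\sum_l\rho^{2k-l}\rho'^{\,l}\leq C(\rho\rho')^k$. Summing over the cells, we get
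\[
\|R'\Psi\|\lesssim a^{-2}\rho'L^3\,\mu^{\delta k_0/2}.
\]
This is $o(N^{-q})$ if $k_0$ is large.

\emph{Part b).} The contribution of a polynomial to $\nabla_js(x,X)$ is a sum over the tuples that contain $x$ and $x_j$. We number these two points first, use ii), and sum over the other points one at a time with (\ref{eq:sums}). By (\ref{eq:J}), the contribution of $J$ is
\begin{equation}\label{eq:sJ}
\lesssim a\,\omega(x-x_j)^2e^{-|x-x_j|/C}.
\end{equation}
Since $\Omega W\leq T$, the contribution of $Q$ is $\lesssim\eta\,\big((1/\rho'+a\omega)E\big)(x-x_j)$, with $\|E\|_*\leq1$. The contribution of $F$ is
\begin{equation}\label{eq:sF}
\nabla_j\sigma(x-x_j)+\nabla_jf'_2(x,x_j)+\sum_{d\geq3}\sW\big(\nabla_jf_d(x,x_j,\cdot)\big)(X\setminus x_j).
\end{equation}
By Lemma \ref{lm:F} and (\ref{eq:Wbd}), the last two terms are bounded by $E'(x-x_j)$, with $\rho\|E'\|_*\lesssim\mu^{0.58}$. This gives the bound on $\nabla_js$.

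By (\ref{eq:sums}), the parts of $s$ that come from $Q$ and $F$ have bounded gradient in $x$. The part that comes from $J$ is itself bounded. Indeed, boundedly many tuples lie within distance $\rho^{-1/2}$ of $x$, and $|J_k|\leq C$. The other tuples contribute $\lesssim\mu$, by (\ref{eq:J}) and the remark after (\ref{eq:sums}). Hence $|s-h*s|\leq C$.

\emph{Part c).} The bounds on $\sigma$ follow from (\ref{eq:ubd}), (\ref{eq:reg}) and $\int\nabla\sigma=0$. In (\ref{eq:major}) we take $k_l=|\nabla Q_{l+2}|$, and for $l=0$ we add (\ref{eq:sJ}) and $E'$. The integral of $\Omega W$ over a product of unit cells is at most $C\gamma$. Therefore $\sum_l\rho^{l+1}\int k_l\lesssim\gamma\eta+\mu+\mu^{0.58}$, as required.

\emph{Part d).} Fix $N$, rescale to the unit torus, and let $g_i\to g$. The potentials converge in $L^p$ for all $p<\infty$, and the kernels of $J,Q,F$ are bounded in $W^{2,p}$. Along a subsequence they converge in $C^1$ to solutions of the equations at $g$, which obey the same bounds. By the uniqueness statements above, these are the solutions we constructed. Hence $e_n$ is continuous.

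Finally, let $g=N^{-10}$. Every term of $\cE[F]$ carries a factor $\mu_0$ or $\gamma$, or is quadratic in $F$. So the smaller ball $[\cE]\leq N^{-10}$ is invariant, and it contains the fixed point. It follows that $[\,|\nabla F|^2]+[\sM(J+Q)]\lesssim N^{-10}$. The mean of a Wick kernel of degree $d$ of these polynomials is then $\lesssim N^{-10}N^{1-d}$; this also holds for $d=0$. Since $|\sW(1^{\otimes d})|\leq(CN)^d$, we conclude that $|e_n|\lesssim N^{-9}$. This completes the proof of Theorem \ref{thm:S}. \qed

\begin{thebibliography}{99}

\bibitem{BBCS1} C. Boccato, C. Brennecke, S. Cenatiempo, B. Schlein. The excitation spectrum of Bose gases interacting through singular potentials. \emph{J. Eur. Math. Soc.} {\bf 22} (2020). arXiv:1704.04819.

\bibitem{BBCS2} C. Boccato, C. Brennecke, S. Cenatiempo, B. Schlein. Bogoliubov theory in the Gross--Pitaevskii limit. \emph{Acta Math.} {\bf 222} (2019). arXiv:1801.01389.

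\bibitem{Bog} N. N. Bogoliubov. On the theory of superfluidity. \emph{J. Phys. (USSR)} {\bf 11} (1947).

\bibitem{BCS} C. Brennecke, M. Caporaletti, B. Schlein. Excitation spectrum for Bose gases beyond the Gross--Pitaevskii regime. arXiv:2104.13003.

\bibitem{Br} M. Brooks. Diagonalizing Bose gases in the Gross--Pitaevskii regime and beyond. arXiv:2310.11347.

\bibitem{CDZ} H. D. Cornean, J. Derezi\'nski, P. Zi\'n. On the infimum of the energy-momentum spectrum of a homogeneous Bose gas. \emph{J. Math. Phys.} {\bf 50} (2009). arXiv:math-ph/0511007.

\bibitem{DN} J. Derezi\'nski, M. Napi\'orkowski. Excitation spectrum of interacting bosons in the mean-field infinite-volume limit. \emph{Ann. Henri Poincar\'e} {\bf 15} (2014). arXiv:1305.3641.

\bibitem{Dy} F. J. Dyson. Ground-state energy of a hard-sphere gas. \emph{Phys. Rev.} {\bf 106} (1957).

\bibitem{Fee} E. Feenberg. \emph{Theory of Quantum Fluids}. Academic Press, 1969.

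\bibitem{Fey} R. P. Feynman. Atomic theory of the two-fluid model of liquid helium. \emph{Phys. Rev.} {\bf 94} (1954).

\bibitem{F} S. Fournais. Length scales for BEC in the dilute Bose gas. In \emph{Partial Differential Equations, Spectral Theory, and Mathematical Physics}, EMS Press, 2021.

\bibitem{FS} S. Fournais, J. P. Solovej. The energy of dilute Bose gases. \emph{Ann. of Math.} {\bf 192} (2020). arXiv:1904.06164.

\bibitem{GT} D. Gilbarg, N. S. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Second edition, Springer, 1983.

\bibitem{HHNST} F. Haberberger, C. Hainzl, P. T. Nam, R. Seiringer, A. Triay. The free energy of dilute Bose gases at low temperatures. arXiv:2304.02405.

\bibitem{J} L. Junge. Propagation of condensation via Neumann localization in the dilute Bose gas. arXiv:2603.20776.

\bibitem{Lan} L. D. Landau. Theory of the superfluidity of helium II. \emph{Phys. Rev.} {\bf 60} (1941).

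\bibitem{LP} G. Last, M. Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2018.

\bibitem{LY} E. H. Lieb, J. Yngvason. Ground state energy of the low density Bose gas. \emph{Phys. Rev. Lett.} {\bf 80} (1998).

\bibitem{OAI} OpenAI. Ground-state condensation in the dilute hard-sphere gas; Quantum depletion for fixed bounded repulsive potentials. Preprints, github.com/openai/math, 2026.

\bibitem{RC} L. Reatto, G. V. Chester. Phonons and the properties of a Bose system. \emph{Phys. Rev.} {\bf 155} (1967).

\bibitem{SC} L. Saloff-Coste. Uniformly elliptic operators on Riemannian manifolds. \emph{J. Differential Geom.} {\bf 36} (1992).

\bibitem{Sei} R. Seiringer. The excitation spectrum for weakly interacting bosons. \emph{Comm. Math. Phys.} {\bf 306} (2011). arXiv:1008.5349.

\end{thebibliography}

\end{document}
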